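\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sm}{\setminus}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wu}{\widehat{u}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Unknotting numbers up to topological concordance]{The Blanchfield pairing and unknotting numbers up to topological concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Blanchfield pairing of a knot $K$ bounds its unknotting number from below, and so does its group. We show that these are the only obstructions once $K$ may be changed by a topological concordance whose exterior is homotopy equivalent to that of $K$: the least unknotting number which can be reached in this way is given by an exact algebraic formula. In particular, every knot is topologically concordant to a knot whose unknotting number is at most the larger of its algebraic unknotting number and its bridge number plus one. The same method shows that a closed $3$-manifold with torsion-free first homology, whose group is normally generated by $k$ elements, is topologically homology cobordant to surgery on a $k$-component link in $S^3$. Both statements fail smoothly, and neither requires the fundamental group to be good.
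\end{abstract}
\maketitle

\section{Introduction}

Most classical lower bounds on the unknotting number $u(K)$ of a knot $K$ can be read off from its Blanchfield pairing $\Bl(K)$~\cite{Blanchfield}. Borodzik and Friedl~\cite{BF1} gathered them into one integer $n(K)$, the least size of a hermitian matrix $A$ over $\Lambda:=\Z[t^{\pm1}]$ which presents $\Bl(K)$ and for which $A(1)$ is diagonalizable over $\Z$. They then proved that $n(K)$ equals the \emph{algebraic unknotting number}, that is, the least number of crossing changes which turn $K$ into a knot with Alexander polynomial one~\cite{BF2}. Lower bounds for links followed in~\cite{BFP}, and Conway, in his computation of the Blanchfield pairing of a link, asked whether such methods can actually compute unlinking and splitting numbers~\cite{Conway}.

Already for knots something is missing, because the method stops at a knot with Alexander polynomial one and not at the unknot. Such a knot is topologically slice~\cite{FQ}, so one may hope to dispose of it by changing $K$ within its topological concordance class. However, the concordance must now be performed \emph{before} the crossing changes. It therefore has to be built over the group of $K$, where the disc embedding theorem is not available. Indeed, this group contains a nonabelian free group if $K$ is nontrivial, and such groups are not good according to the recent preprint~\cite{OpenAI}. The purpose of this paper is to construct the concordance nonetheless.

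\medskip
Let $X_K$ be the exterior of $K$. We write $K'\succeq K$ if there is a locally flat concordance between $K$ and $K'$ whose exterior $W$ is such that the inclusion $X_K\to W$ is a homotopy equivalence. This is much stronger than topological concordance. It provides a degree one map $X_{K'}\to X_K$ which is a homology equivalence over $\Z[\pi_1(X_K)]$, much as in Kawauchi's imitation theory~\cite{Kawauchi}, so that $K$ and $K'$ have isometric Blanchfield pairings. Our main result determines which unknotting numbers can be achieved.

\begin{theorem}\label{thm:main}
Let $K$ be a knot with group $\pi$, meridian $\mu\in\pi$ and Alexander polynomial $\Delta_K$. There is a knot $K'\succeq K$ with $u(K')\leq k$ if and only if there are $g_1,\dots,g_k\in\pi$ and a hermitian $k\times k$ matrix $A$ over $\Lambda$ such that
\begin{enumerate}
\item adding the $k$ relations $[\mu,g_i\mu g_i^{-1}]=1$ to $\pi$ gives $\Z$;
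\item $\det A\doteq\Delta_K$, the matrix $A(1)$ is congruent over $\Z$ to a diagonal matrix, and
$$\Bl(K)\big([\mu,g_i],[\mu,g_j]\big)=(A^{-1})_{ij}\in\Q(t)/\Lambda\quad\text{for all } i,j.$$
\end{enumerate}
\end{theorem}

The two conditions can almost be separated. Set
$$\wu(K):=\min\{u(K')\mid K'\succeq K\},$$
and let $a(K)$ be the least $k$ for which condition (1) can be met. This is the algebraic Casson--Whitney number of the group~\cite{JKRS}, a variant of the Ma--Qiu index~\cite{MaQiu}. Let $m(K)$ be the least number of generators of the Alexander module. It is at most $a(K)$ and at most $n(K)$.

\begin{corollary}\label{cor:max}
Every knot $K$ satisfies
$$\max\{a(K),n(K)\}\ \leq\ \wu(K)\ \leq\ \max\{a(K),n(K),m(K)+2\}.$$
In particular, a knot of bridge number $b$ is topologically concordant to a knot of unknotting number at most $\max\{n(K),b+1\}$, and $\wu(K)=n(K)$ whenever $n(K)>b$.
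\end{corollary}

The smooth analogue, which concerns the concordance unknotting number of Owens and Strle~\cite{OwensStrle}, is false. For instance, let $q\geq4$ be prime to $3$. The least unknotting number in the smooth concordance class of the torus knot $T(3,q)$ is $q-1$, whereas in its topological concordance class it is $\lceil 2q/3\rceil$, see Proposition~\ref{prop:torus}.

\medskip
The method also applies to Dehn surgery. If a $3$-manifold is surgery on a $k$-component link in $S^3$, then its group has \emph{weight} at most $k$, meaning that it is normally generated by $k$ elements. Aschenbrenner, Friedl and Wilton~\cite{AFW} asked about the converse for $k=1$ and first Betti number one. Hedden, Kim, Mark and Park~\cite{HKMP} found manifolds of weight one with first homology $\Z$ which are not even smoothly homology cobordant to surgery on a knot. Topologically, the answer is the opposite. For closed $3$-manifolds, write $M'\succeq M$ if there is a topological cobordism $W$ between them such that $M\to W$ is a homotopy equivalence. Such a $W$ is in particular a homology cobordism.

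\begin{theorem}\label{thm:surgery}
Let $M$ be a closed connected oriented $3$-manifold and let $k\geq1$. Some $M'\succeq M$ is integral surgery on a $k$-component link in $S^3$ if and only if $\pi_1(M)$ is normally generated by $k$ elements with respect to which the linking form of $M$ is presented by a symmetric integer matrix. If $H_1(M)$ is torsion-free, this happens if and only if $\pi_1(M)$ has weight at most $k$.
\end{theorem}

Let us describe the idea of the proofs and its origins. Cochran, Friedl and Teichner~\cite{CFT}, building on Freedman and Teichner~\cite{FT2}, showed that a slice link remains topologically slice when a null-homotopic handlebody in the slice disc exterior is modified, provided that the modification is invisible to Milnor invariants of length up to twice the number of double points of the null-homotopy; see also~\cite{CKP}. Their argument works over any group. We need two further ingredients. First, our modification is prescribed in one manifold but takes effect in another, so that isotopies in the former can be used to make it invisible in the latter. Second, in the case of knots the relevant handlebody carries a meridian and is not null-homotopic. We deal with this by working in the Milnor group of an infinite cyclic cover. This leads to an infinitely presented group which is good, and to a growth estimate in the spirit of~\cite{FT1,KQ}.

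\begin{remark}\label{rem:limits}
In general $\wu(K)$ is only an upper bound for the least unknotting number in the whole topological concordance class of $K$. For example, a nontrivial knot with $\Delta_K=1$ is topologically slice but has $\wu(K)\geq a(K)\geq1$. Moreover, we do not settle the corresponding problem for unlinking and splitting numbers. Our proof uses that the group of the unknot grows slowly, which the group of an unlink does not.
\end{remark}

The plan of the paper is the following. Section~\ref{sec:prelim} collects the tools that we need. Section~\ref{sec:proof} proves a general transfer theorem and deduces Theorem~\ref{thm:main} from it. Section~\ref{sec:applications} contains the proofs of Corollary~\ref{cor:max} and Theorem~\ref{thm:surgery}, as well as the example of torus knots. An algebraic lemma is proved in the appendix.

\subsection*{Notation and conventions.}
Manifolds are oriented, and $3$-manifolds are compact and connected. We write $[a,b]=aba^{-1}b^{-1}$, and $G^{(e)}$ for the $e$-th derived subgroup of a group $G$. The involution on $\Q(t)$ is given by $\overline t=t^{-1}$, and $\doteq$ means equality up to a unit of $\Lambda$. We normalize $\Delta_K(1)=1$. Elements of $\pi^{(1)}$ are also viewed as elements of the Alexander module $H_1(X_K;\Lambda)=\pi^{(1)}/\pi^{(2)}$.

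\section{Preliminaries}\label{sec:prelim}

Subsection~\ref{sub:blanchfield} deals with linking numbers and the relation $\succeq$, Subsection~\ref{sub:handlebodies} with handlebodies, and Subsection~\ref{sub:four} with the input from $4$-manifold topology.

\subsection{The Blanchfield pairing}\label{sub:blanchfield}

Let $c,c'\subset X_K$ be disjoint null-homologous curves with chosen lifts $\widetilde c,\widetilde c'$ to the infinite cyclic cover. Choose a $2$-chain $\sigma$ with $\partial\sigma=\Delta_K\widetilde c$. The \emph{equivariant linking number}~\cite{KY} is
$$\widetilde\lk(c,c')=\frac1{\Delta_K}\sum_{r\in\Z}(\sigma\cdot t^r\widetilde c')\,t^r\in\Q(t).$$
It is hermitian, its value at $t=1$ is the ordinary linking number, and its class modulo $\Lambda$ is $\Bl(K)(c,c')$. The other usual conventions for $\Bl(K)$ replace the matrix $A$ of Theorem~\ref{thm:main} by $-A$ or $\pm A^T$, and so do not affect our statements.

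\begin{lemma}\label{lem:torsion}
Let $Y$ be obtained from $X_K$ by surgery on a framed link of null-homologous curves, whose equivariant linking matrix $\LL$ satisfies $\det\LL(1)=\pm1$. Then $H_1(Y;\Lambda)$ has order $\Delta_K\det\LL$. If $H_1(Y;\Lambda)=0$, then $\LL^{-1}$ has entries in $\Lambda$.
\end{lemma}
\begin{proof}
Let $X^\circ$ be the exterior of the link in $X_K$. Since $X_K$ is acyclic over $\Q(t)$, the meridians of the link form a basis of $H_1(X^\circ;\Q(t))$ and its boundary tori form a basis of $H_2(X^\circ;\Q(t))$. The matrix $\LL$ expresses the longitudes in terms of the meridians. Multiplicativity of Reidemeister torsion, applied to the pairs $(X_K,X^\circ)$ and $(Y,X^\circ)$, therefore gives $\tau(Y)\doteq\tau(X_K)\det\LL$. For both manifolds, $\tau$ is the order of the Alexander module divided by $t-1$~\cite{Milnor62}, and the first claim follows. If $H_1(Y;\Lambda)=0$, then the longitudes generate $H_1(X^\circ;\Lambda)$, so the meridians are $\Lambda$-linear combinations of them.
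\end{proof}

We extend the notation $M'\succeq M$ to $3$-manifolds with identified boundaries by using cobordisms relative to the boundary. If $W$ is such a cobordism and $\pi=\pi_1(M)$, then
$$H_*(W,M';\Z[\pi])\cong H^{4-*}(W,M;\Z[\pi])=0.$$
Hence the composition $M'\to W\simeq M$, which can be taken to be the identity on the boundary, is a degree one $\Z[\pi]$-homology equivalence. It is surjective on fundamental groups, and it induces isometries of linking forms and of Blanchfield pairings.

If $X_{K'}\succeq X_K$ and the meridians correspond, then $K'\succeq K$. Indeed, gluing $S^1\times D^2\times[0,1]$ and two $4$-balls to $W$ gives a homotopy $4$-sphere, so that $W$ is the exterior of a concordance in $S^3\times[0,1]$ by the topological Poincar\'e conjecture and the annulus theorem~\cite{Freedman,FQ}.

\subsection{Handlebodies}\label{sub:handlebodies}

A \emph{replacement} of a handlebody $H$ is a $3$-manifold $H'$ with $\partial H'=\partial H$ such that $H_1(\partial H)\to H_1(H')$ is onto and has the same kernel as $H_1(\partial H)\to H_1(H)$. If $H$ lies in the interior of $Y$, we write $Y(H'):=(Y\sm\Int H)\cup H'$. The basic example is Matveev's Borromean surgery, in which $H$ and $H'$ are both handlebodies of genus three.

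\begin{lemma}[\cite{Matveev,NS}]\label{lem:replacement}\leavevmode
\begin{enumerate}
\item Every integral homology sphere can be turned into $S^3$ by replacing a handlebody.
\item If $\Delta_J=1$, then $(S^3,J)$ can be turned into $(S^3,\mathrm{unknot})$ by replacing a handlebody in $X_J$ all of whose loops are null-homologous in $X_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\cite{Matveev}, a homology sphere is related to $S^3$ by a sequence of Borromean surgeries. A knot with $\Delta_J=1$ is S-equivalent to the unknot~\cite{Trotter}, so by~\cite{NS} it can be unknotted by doubled-delta moves. These are Borromean surgeries along handlebodies whose three cores have linking number zero with the knot. In both cases the pieces which are glued in are neighborhoods of graphs, so each handlebody in the sequence can be isotoped off the earlier ones. The surgeries can thus be done simultaneously. It remains to join the handlebodies by $1$-handles along a tree.
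\end{proof}

\begin{lemma}\label{lem:lifting}
Suppose that a $3$-manifold $Y$ is obtained from a $3$-manifold $Z$ by attaching $2$-handles, $3$-handles and possibly a collar. Let $H\subset\Int Y$ be a based handlebody, let $\gamma_1,\dots,\gamma_r$ be a basis of $\pi_1(H)$, and let $z_i\in\pi_1(Z)$ have the same image in $\pi_1(Y)$ as $\gamma_i$. Then an ambient isotopy of $Y$, fixed on the boundary, moves $H$ into $\Int Z$ in such a way that $\gamma_i$ represents $z_i$ for every $i$.
\end{lemma}
\begin{proof}
View $H$ as a neighborhood of a wedge of circles representing the $\gamma_i$. By general position, this graph can be moved off the $3$-handles and the cocores of the $2$-handles, and hence into $\Int Z$. Now $\gamma_i$ differs from $z_i$ by a product of conjugates of attaching circles of $2$-handles and their inverses. To insert one such factor, drag a finger of $\gamma_i$ along an arc which represents the conjugating element and misses the rest of the graph, and slide it across the $2$-handle. This is an isotopy in $Y$.
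\end{proof}

\subsection{Spheres in $4$-manifolds}\label{sub:four}

We use the fact that every homology $3$-sphere bounds a contractible topological $4$-manifold~\cite{Freedman}, and two embedding theorems. The first is the sphere embedding theorem~\cite[Chapter~5]{FQ}, \cite[Theorem~B]{PRT}. We state it for elementary amenable groups, which are good because good groups include $\Z$ and finite groups and are closed under extensions and direct limits~\cite{FQ,FT1}. The equivariant intersection form is denoted by $\lambda$.

\begin{theorem}\label{thm:sphere}
Let $T$ be a connected $4$-manifold, not necessarily compact, with elementary amenable fundamental group. Let $a_1,\dots,a_r$ and $b_1,\dots,b_r$ be framed immersed spheres in $T$. Suppose that $\lambda(a_i,a_j)=0$, that the $a_i$ have vanishing self-intersection numbers, and that $\lambda(a_i,b_j)=\delta_{ij}$. Then the $a_i$ are homotopic to disjoint locally flat embedded spheres which have geometrically dual immersed spheres.
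\end{theorem}

The second holds over every group. A subset of $W$ is \emph{$\pi_1$-null} if all its loops are null-homotopic in $W$.

\begin{theorem}[{\cite[Theorem~6.1]{FQ}}]\label{thm:null}
Let $S_1,\dots,S_{2c}$ be framed immersed spheres in a compact $4$-manifold $W$, with $\pi_1$-null union. Suppose that $S_{2e-1}$ and $S_{2e}$ have a distinguished intersection point for each $e$, and that all other intersections and self-intersections are paired by Whitney discs. Then $W$ is s-cobordant, relative to its boundary, to a connected sum $W'\# c(S^2\times S^2)$, in such a way that the classes of the $S_j$ correspond to the factor spheres.
\end{theorem}

The group to which Theorem~\ref{thm:sphere} will be applied is
$$\MM_d:=\big\langle\, t,y_1,\dots,y_d \ \big|\ [y_j,gy_jg^{-1}]=1 \text{ for all $j$ and all words $g$ of $t$-exponent sum zero}\,\big\rangle.$$
The kernel of the $t$-exponent map $\MM_d\to\Z$ is the free Milnor group~\cite{Milnor54} on the elements $t^sy_jt^{-s}$ with $s\in\Z$. Each of these elements has abelian normal closure in the kernel, so Fitting's theorem gives the following.

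\begin{lemma}\label{lem:milnor}
Any $r$ of the elements $t^sy_jt^{-s}$ generate a nilpotent subgroup of $\MM_d$ of class at most $r$. In particular $\MM_d$ is an extension of $\Z$ by a locally nilpotent group, and hence is elementary amenable.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with the $4$-dimensional part of the argument. Note that in the next statement nothing is assumed about $\pi_1(M)$ or about the loop $t$.

\begin{proposition}\label{prop:key}
Let $P$ be a handlebody in the interior of a $3$-manifold $M$, and let $t,x_1,\dots,x_g$ be a basis of $\pi_1(P)$ such that each $x_i$ is null-homotopic in $M$. Then there are an integer $d$ and a homomorphism
$$\theta\colon\pi_1(P)\to\MM_d,\qquad \theta(t)=t,\quad\theta(x_i)\in\langle y_1,\dots,y_d\rangle,$$
with the following property. If $H\subset\Int P$ is a handlebody whose loops lie in $\ker\theta$, then $M(H')\succeq M$ for every replacement $H'$ of $H$.
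\end{proposition}

\begin{proof}
Set $\pi=\pi_1(M)$. We proceed in four steps. The first two do not involve $H$.

\smallskip
\emph{Step 1: the homomorphism $\theta$.} Represent the $x_i$ by disjoint curves in $\Int P\times\{\frac12\}$. They bound generically immersed discs in $M\times[0,\frac12]$, with $c$ double points in total, say. Put $d=2c$. Replace a ball around each double point by the complement of a ball around $(p,p)$ in $S^2\times S^2$, and replace the two sheets by what remains of $S^2\times\{p\}$ and $\{p\}\times S^2$. This produces disjoint embedded discs $E_1,\dots,E_g$ in
$$W_0:=(M\times[0,1])\,\#\,c(S^2\times S^2).$$
For $q\neq p$, the spheres $S^2\times\{q\}$ and $\{q\}\times S^2$ in the various summands give framed embedded spheres $S_1,\dots,S_d$. The sphere $S_{2e-1}$ meets $S_{2e}$ in one point, the $S_j$ are otherwise disjoint, and each $S_j$ meets $\bigcup E_i$ in exactly one point.

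Let $B\subset W_0$ be the union of $P\times[\frac12,1]$ and thin $2$-handles with cores $E_i$. From now on we identify $P$ with $P\times\{1\}=B\cap\partial W_0$. We have $\pi_1(B)=\langle t\rangle$, and $D_j:=S_j\cap B$ is a parallel copy of a cocore. The exterior $Z_0$ of the discs $D_j$ in $B$ is homotopy equivalent to the union of $P$ with the punctured discs $E_i$. Thus $\pi_1(Z_0)$ is free on $t$ and on meridians $y_1,\dots,y_d$ of the $D_j$, and $x_i$ is the product of those $y_j$ for which $D_j$ meets $E_i$. We define $\theta$ as the composition $\pi_1(P)\to\pi_1(Z_0)\to\MM_d$.

\smallskip
\emph{Step 2: a manifold with fundamental group $\MM_d$.} List the defining relators of $\MM_d$ as $\rho_1,\rho_2,\dots$. A finger move of $D_j$ with itself, along an arc corresponding to $g$, adds the relator $[y_j,gy_jg^{-1}]$ to the group of the exterior~\cite{Casson}, \cite[Section~1.5]{FQ}. Perform such moves inside $B$ for $\rho_1,\dots,\rho_n$, and let $Z_n\subset B$ be the exterior of the resulting immersed discs. Then $\pi_1(Z_n)$ is the quotient of $\pi_1(Z_0)$ by $\rho_1,\dots,\rho_n$. Each $g$ that occurs has $t$-exponent sum zero, so all the new double point loops are null-homotopic in $B$. No new intersections between distinct spheres are created. Consequently, for every $n$,
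\begin{equation}\label{eq:null}
\text{the union of the immersed spheres $S_1,\dots,S_d$ is $\pi_1$-null in $W_0$.}
\end{equation}

We construct compact submanifolds $T_n\subset Z_n$, each built from a collar on $P$ by attaching $1$- and $2$-handles, such that $\pi_1(T_n)\to\pi_1(Z_n)$ is an isomorphism, together with embeddings $T_n\to T_{n+1}$ which fix $P$. For $T_0$, take the handles of index at most two in a handle decomposition of $Z_0$ relative to $P$. Given $T_n$, general position allows us to choose the arc of the next finger move disjoint from a $2$-dimensional spine of $(T_n,P)$. After shrinking $T_n$ towards this spine, it misses the finger move and so lies in $Z_{n+1}$. Let $T_{n+1}$ be its union with the handles of index at most two in a handle decomposition of $Z_{n+1}$ relative to it. All these handle decompositions are taken without $0$-handles.

Let $T_\infty$ be the abstract increasing union of the manifolds $\Int T_n\cup\Int P$ along these embeddings. This is a $4$-manifold with boundary $\Int P$ and fundamental group $\MM_d$, and the inclusion of the boundary induces $\theta$. Every compact subset of $T_\infty$ lies in some $T_n$.

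\smallskip
\emph{Step 3: the replacement.} Let $H$ and $H'$ be as in the statement. Let $\gamma_1,\dots,\gamma_r\subset\Int H$ be disjoint core circles, dual to a system of meridian discs. Each $\gamma_i$ bounds an immersed disc in $T_\infty$, and we give $\gamma_i$ the framing which extends over the normal bundle of this disc.

The closed manifold $N=-H\cup_\partial H'$ has first homology $\Z^r$, generated by the $\gamma_i$. The boundary of the $i$-th meridian disc of $H$ bounds a surface in $H'$. Together they form a closed surface $F_i\subset N$ which meets $\gamma_i$ once and misses the other $\gamma_j$. Hence surgery on $N$ along the framed circles $\gamma_i$ gives a homology sphere. Cap off the trace of this surgery with a contractible manifold, to obtain a $4$-manifold $V$ with boundary $N$. Read from the other side, $V$ is a contractible manifold with $r$ $2$-handles attached, whose cocores $C_i$ are bounded by the $\gamma_i$. So $V$ is simply connected and, since $F_i\cdot C_j=\delta_{ij}$, the $F_i$ form a basis of $H_2(V)$. The intersection form of $V$ vanishes because the $F_i$ lie in the boundary. Represent $[F_i]$ by a framed immersed sphere $a_i\subset\Int V$. Then $H_*(V,H)$ is concentrated in degree two, where it is free on the $a_i$ and the $C_i$.

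Since the loops of $H$ lie in $\ker\theta$, the manifold $T_\infty\cup_HV$ has fundamental group $\MM_d$. Let $b_i$ be the union of $C_i$ and the disc in $T_\infty$ bounded by $\gamma_i$. It is a framed immersed sphere by our choice of framing. All intersections involving the $a_i$ take place in the simply connected manifold $V$. Therefore $\lambda(a_i,a_j)=0$, the self-intersection numbers of the $a_i$ vanish, and $\lambda(a_i,b_j)=\delta_{ij}$. By Lemma~\ref{lem:milnor} and Theorem~\ref{thm:sphere}, the $a_i$ are homotopic to disjoint embedded spheres $A_i$ with geometric duals. By compactness, the spheres, their duals and the homotopies lie in $T_n\cup_HV$ for some $n$. Fix such an $n$, and from now on let $S_j$ denote the spheres after $n$ finger moves.

\smallskip
\emph{Step 4: surgery.} The manifold $W_1:=W_0\cup_HV$ is a cobordism from $M=M\times\{0\}$ to $M(H')$. The loops of $H$ have $t$-exponent sum zero, so they are null-homotopic in $B$, and hence $\pi_1(W_1)=\pi$. The module $H_*(W_1,M;\Z[\pi])$ is concentrated in degree two, where it is free on the $S_j$, the $a_i$ and the $b_i$.

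As $T_n\subset Z_n$, the spheres $A_i$ lie in $W_1$ and are disjoint from the $S_j$. They have trivial normal bundles. Let $W_2$ be the result of surgery on them. The geometric duals show that the meridians of the $A_i$ are null-homotopic in their exterior, so $\pi_1(W_2)=\pi$. Since $\lambda(a_i,b_j)=\delta_{ij}$, the surgery removes the classes $a_i$ and $b_i$. Thus $H_*(W_2,M;\Z[\pi])$ is concentrated in degree two and is free on the $S_j$.

By~\eqref{eq:null}, the union of the $S_j$ is $\pi_1$-null in $W_2$. Apart from the $c$ distinguished points, its double points come from finger moves. They occur in pairs with opposite signs and trivial group elements, and so are paired by Whitney discs. By Theorem~\ref{thm:null}, $W_2$ is s-cobordant relative to its boundary to $W\#c(S^2\times S^2)$, with the $S_j$ corresponding to the factor spheres. Then $W$ is a cobordism from $M$ to $M(H')$ with $\pi_1(W)=\pi$ and $H_*(W,M;\Z[\pi])=0$. By Whitehead's theorem, $M\to W$ is a homotopy equivalence.
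\end{proof}

To use Proposition~\ref{prop:key}, we need to know that $\ker\theta$ is large.

\begin{lemma}\label{lem:growth}
Let $F$ be the free group on $t,x_1,\dots,x_g$, and let $\theta\colon F\to\MM_d$ satisfy $\theta(t)=t$ and $\theta(x_i)\in\langle y_1,\dots,y_d\rangle$. Let $\varphi\colon F\to G$ be a homomorphism which maps the normal closure of the $x_i$ onto a perfect group $R$. Then $R\subset\varphi(\ker\theta)$.
\end{lemma}
\begin{proof}
Let $F_s$ be the subgroup generated by the $t^lx_it^{-l}$ with $|l|\leq s$, so that $R=\bigcup_s\varphi(F_s)$. As $R$ is perfect, there is a $p$ such that $\varphi(F_0)\subset\varphi(F_p)^{(1)}$. Conjugating by powers of $t$ gives $\varphi(F_s)\subset\varphi(F_{s+p})^{(1)}$ for every $s$, and by induction
$$\varphi(F_s)\subset\varphi\big(F_{s+ep}^{(e)}\big)\quad\text{for all } s,e\geq0.$$
By Lemma~\ref{lem:milnor}, the group $\theta(F_{s+ep})$ is nilpotent of class at most $d(2s+2ep+1)$. The $e$-th derived subgroup of a group lies in the $2^e$-th term of its lower central series. Hence $F_{s+ep}^{(e)}\subset\ker\theta$ as soon as $2^e>d(2s+2ep+1)$, which holds for $e$ large.
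\end{proof}

We can now prove the transfer theorem, from which both of our main results follow.

\begin{theorem}\label{thm:transfer}
Let $M$ and $Y$ both be obtained from a $3$-manifold $X$ by attaching $2$- and $3$-handles. Let $R\subset\pi_1(Y)$ be the image of $\ker(\pi_1(X)\to\pi_1(M))$. Suppose that $R$ is perfect and that $\pi_1(Y)/R$ is cyclic. Then any handlebody $H\subset\Int Y$ whose loops lie in $R$ can be isotoped in $Y$ into $\Int X$ in such a way that $M(H')\succeq M$ for every replacement $H'$ of $H$.
\end{theorem}
\begin{proof}
Choose a Heegaard handlebody $P\subset\Int Y$ of positive genus, so that $Y$ is obtained from $P$ by attaching $2$-handles, $3$-handles and a collar. As $\pi_1(Y)/R$ is cyclic, the Euclidean algorithm gives a basis $t,x_1,\dots,x_g$ of $\pi_1(P)$ in which each $x_i$ maps into $R$. By the definition of $R$ and Lemma~\ref{lem:lifting} with $Z=X$, we can move $P$ into $\Int X$ so that each $x_i$ is null-homotopic in $M$. Since we used an ambient isotopy of $Y$, it is still a Heegaard handlebody of $Y$.

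Apply Proposition~\ref{prop:key} to $P\subset M$ to obtain $\theta$. Let $\varphi\colon\pi_1(P)\to\pi_1(Y)$ be the natural surjection, and let $R_0\subset R$ be the image of the normal closure of the $x_i$. The quotient $\pi_1(Y)/R_0$ is cyclic and $R$ is perfect, so $R_0=R$. By Lemma~\ref{lem:growth}, every element of $R$ lifts to $\ker\theta$. By Lemma~\ref{lem:lifting} with $Z=P$, we can therefore isotope $H$ in $Y$ into $\Int P$ so that its loops lie in $\ker\theta$. Proposition~\ref{prop:key} now gives the conclusion.
\end{proof}

We turn to crossing changes. A \emph{crossing disc} for $K$ is an embedded disc which meets $K$ in two points of opposite signs, and a crossing change is a $\pm1$ surgery on its boundary. A knot has unknotting number at most $k$ if and only if it can be unknotted using $k$ disjoint crossing discs. We regard a crossing disc as two meridian discs joined by a band. With a suitable basing, its two meridians are $\mu$ and $g\mu^{-1}g^{-1}$ for some $g\in\pi$, and its boundary represents $[\mu,g]$. We then say that the disc has \emph{type} $g$. Every $g$ occurs.

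\begin{proposition}\label{prop:geometric}
Suppose that crossing changes along disjoint discs of types $g_1,\dots,g_k$ turn $K$ into a knot $J$ with $\Delta_J=1$, and that the $g_i$ satisfy condition (1) of Theorem~\ref{thm:main}. Then there is a knot $K'\succeq K$ with $u(K')\leq k$.
\end{proposition}
\begin{proof}
Thicken the discs to disjoint balls $B_1,\dots,B_k$, outside of which $K$ and $J$ agree, and let $X$ be the exterior of $K\cup B_1\cup\dots\cup B_k$. Each $B_i$ meets $K$ and $J$ in trivial two-string tangles. Hence $M:=X_K$ is obtained from $X$ by attaching one $2$-handle along a curve $\beta_i\subset\partial B_i$ for each $i$, and $Y:=X_J$ is obtained in the same way using curves $\beta_i'$. The two tangles in $B_i$ differ by a full twist, so they glue to a Hopf link. It follows that killing both $\beta_i$ and $\beta_i'$ amounts to killing $\beta_i$ and making the two meridians of the $i$-th crossing disc commute. With $R$ as in Theorem~\ref{thm:transfer}, we get
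$$\pi_1(Y)/R\ \cong\ \pi_1(X)/\langle\!\langle\beta_i,\beta_i'\rangle\!\rangle\ \cong\ \pi/\langle\!\langle[\mu,g_i\mu g_i^{-1}]\rangle\!\rangle\ \cong\ \Z.$$
Thus $R$ is the commutator subgroup of $\pi_1(Y)$, and it is perfect because $\Delta_J=1$.

By Lemma~\ref{lem:replacement}, there are a handlebody $H\subset Y$ with loops in $R$ and a replacement $H'$ which turns $(S^3,J)$ into $(S^3,\mathrm{unknot})$. This property is unaffected by isotopies of $H$ in $Y$. By Theorem~\ref{thm:transfer}, we may assume that $H\subset\Int X$ and $M(H')\succeq M$. Since $H$ misses $K$ and the balls $B_i$, the knot $K$ defines a knot $K'$ in $S^3(H')\cong S^3$, and the $k$ crossing changes in the $B_i$ unknot it. Its exterior is $M(H')$, so $K'\succeq K$ by Subsection~\ref{sub:blanchfield}.
\end{proof}

It remains to realize a presentation of the Blanchfield pairing by crossing discs of prescribed types. Without the control on the types, this is the main result of~\cite{BF2}.

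\begin{proposition}\label{prop:realize}
If $g_1,\dots,g_k$ and $A$ satisfy condition (2) of Theorem~\ref{thm:main}, then there are crossing changes along disjoint discs of types $g_1,\dots,g_k$ which turn $K$ into a knot with Alexander polynomial one.
\end{proposition}
\begin{proof}
For $i\neq j$ and $p\in\Lambda$, set $U=I+p\Delta_KE_{ij}$, where $E_{ij}$ is the matrix unit. The matrix $\Delta_KA^{-1}$ has entries in $\Lambda$, so the substitution
\begin{equation}\label{eq:move}
A^{-1}\longmapsto UA^{-1}\overline U^T
\end{equation}
does not change $A^{-1}$ modulo $\Lambda$. It therefore preserves condition (2). The matrices $U(1)$ generate $SL_k(\Z)$, so we may assume that $A(1)$ is diagonal, with entries $\varepsilon_1,\dots,\varepsilon_k\in\{\pm1\}$.

Choose disjoint crossing discs of types $g_1,\dots,g_k$. Give the boundary of the $i$-th one the framing $\varepsilon_i$, and let $\LL$ be the equivariant linking matrix of these curves. Both $\LL$ and $A^{-1}$ reduce to the matrix of the Blanchfield pairing on the elements $[\mu,g_i]$. Hence $D:=A^{-1}-\LL$ is a hermitian matrix over $\Lambda$, and $D(1)=0$. Its derivative $D'(1)$ is a skew-symmetric integer matrix. For $p=l(t-1)$ with $l\in\Z$, the substitution~\eqref{eq:move} fixes $A(1)$ and adds $l\varepsilon_j(E_{ij}-E_{ji})$ to $D'(1)$. We can thus arrange that $D'(1)=0$. Then
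$$D=z\,D_0,\qquad z:=(1-t)(1-t^{-1}),$$
for a hermitian matrix $D_0$ over $\Lambda$.

We now modify the bands without changing the types of the discs. The two edges of a band have opposite orientations, and their lifts lie in adjacent sheets of the infinite cyclic cover. Passing a finger of the $i$-th band through the $j$-th band therefore changes $\LL_{ij}$ by $\pm t^rz$ if $i\neq j$, and by $\pm(t^r+t^{-r})z$ if $i=j$. The sign is arbitrary, and so is $r$, since the finger may first wind around $K$. A full twist in the $i$-th band changes $\LL_{ii}$ by $\pm z$. In each case the only other entry to change is $\LL_{ji}=\overline{\LL_{ij}}$. These moves add to $\LL$ any matrix of the form $zD_0$, so we can achieve $\LL=A^{-1}$. By Lemma~\ref{lem:torsion}, the resulting knot has Alexander polynomial $\Delta_K\det A^{-1}\doteq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If conditions (1) and (2) hold, then Propositions~\ref{prop:realize} and~\ref{prop:geometric} produce the knot $K'$.

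Conversely, suppose that $K'\succeq K$ is unknotted by crossing changes along disjoint discs of types $g_1',\dots,g_k'$. As in the proof of Proposition~\ref{prop:geometric}, the quotient of $\pi_1(X_{K'})$ by the commutators $[\mu,g_i'\mu g_i'^{-1}]$ is also a quotient of the group of the unknot. Since it surjects onto $\Z$, it is $\Z$. Let $\LL$ be the equivariant linking matrix of the framed boundaries of the discs. Then $\LL(1)$ is diagonal, and by Lemma~\ref{lem:torsion} the matrix $A:=\LL^{-1}$ has entries in $\Lambda$ and determinant $\Delta_{K'}$ up to a unit. So (1) and (2) hold for $K'$. By Subsection~\ref{sub:blanchfield}, there is a surjection $\pi_1(X_{K'})\to\pi$ which preserves the meridian and induces an isometry of Blanchfield pairings. The images $g_i$ of the $g_i'$, together with $A$, satisfy (1) and (2) for $K$.
\end{proof}

\section{Applications}\label{sec:applications}

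In Subsection~\ref{sub:max} we compare $\wu$ with the algebraic unknotting number, in Subsection~\ref{sub:torus} we treat three-strand torus knots, and in Subsection~\ref{sub:surgery} we prove Theorem~\ref{thm:surgery}.

\subsection{The algebraic unknotting number}\label{sub:max}

The following lemma is of the kind studied by Warfield~\cite{Warfield}. A proof is given in the appendix.

\begin{lemma}\label{lem:tuples}
Let $\mathcal H$ be a $\Lambda$-module generated by $m$ elements, and let $k\geq m+2$. Then $GL_k(\Lambda)$ acts transitively on the generating $k$-tuples of $\mathcal H$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
If the $g_i$ satisfy condition (1), then killing the $[\mu,g_i]$ also makes $\pi$ abelian. Hence these elements generate the Alexander module. As $\Bl(K)$ is nonsingular, a matrix $A$ as in condition (2) then presents $\Bl(K)$. The lower bound thus follows from Theorem~\ref{thm:main}.

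Now let $k=\max\{a(K),n(K),m(K)+2\}$. Choose $g_1,\dots,g_k$ satisfying condition (1), with $g_i=1$ for $i>a(K)$. Adding an identity block to a matrix of size $n(K)$ gives a hermitian $k\times k$ matrix $A_0$ and generators $h_1,\dots,h_k$ of the Alexander module such that $\det A_0\doteq\Delta_K$, the matrix $A_0(1)$ is diagonalizable, and $\Bl(K)(h_i,h_j)=(A_0^{-1})_{ij}$. By Lemma~\ref{lem:tuples}, there is a $U\in GL_k(\Lambda)$ with $[\mu,g_i]=\sum_jU_{ij}h_j$. The matrix $A$ defined by $A^{-1}=UA_0^{-1}\overline U^T$ satisfies condition (2), so $\wu(K)\leq k$.

Finally, if $K$ has bridge number $b$, then $\pi$ is generated by $\mu$ and $b-1$ of its conjugates. Making these commute with $\mu$ makes $\mu$ central, and so gives $\Z$. Hence $m(K)\leq a(K)\leq b-1$, and the remaining assertions follow.
\end{proof}

\subsection{Three-strand torus knots}\label{sub:torus}

The topological $4$-genus $g_4^{\mathrm{top}}(K)$ is a lower bound for the unknotting number of every knot topologically concordant to $K$. When it equals $\wu(K)$, we obtain the minimum over the whole concordance class.

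\begin{proposition}\label{prop:torus}
Let $q\geq4$ be prime to $3$. The least unknotting number of a knot topologically concordant to $T(3,q)$ is $\lceil2q/3\rceil$. The least unknotting number of a knot smoothly concordant to $T(3,q)$ is $q-1$.
\end{proposition}
\begin{proof}
Write $K=T(3,q)$. Baader, Banfield and Lewark~\cite{BBL} proved that $g_4^{\mathrm{top}}(K)=\lceil2q/3\rceil$, by unknotting $K$ with this many null-homologous full twists. By a theorem of Ince~\cite{Ince}, the least number of such twists needed to reach Alexander polynomial one equals the algebraic unknotting number. So $n(K)\leq\lceil2q/3\rceil$. Moreover $a(K)\leq2$ because $K$ has bridge number three, and $m(K)=1$ because its group has two generators. As $\lceil2q/3\rceil\geq3$, Corollary~\ref{cor:max} gives $\wu(K)\leq\lceil2q/3\rceil$, which proves the first claim. The second holds because the smooth $4$-genus and the unknotting number of $K$ both equal $q-1$~\cite{KM}.
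\end{proof}

\subsection{Dehn surgery}\label{sub:surgery}

Let $x_1,\dots,x_k$ generate $H_1(M)$ and let $A$ be a symmetric integer $k\times k$ matrix. On the direct summand $S:=\Z^k\cap A\Q^k$ of $\Z^k$, define a rational symmetric form by $\phi_A(r,r')=u^Tr'$, where $r=Au$ and $u\in\Q^k$. We say that $A$ \emph{presents the linking form with respect to the $x_i$} if the resulting map $\Z^k\to H_1(M)$ has kernel $A\Z^k$, and if $\phi_A$ reduces modulo $\Z$ to the linking form on the torsion subgroup $S/A\Z^k$.

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Suppose that $M'\succeq M$ is integral surgery on a $k$-component link. The meridians of the link normally generate $\pi_1(M')$, and up to sign the linking matrix presents the linking form with respect to them. By Subsection~\ref{sub:blanchfield}, their images in $\pi_1(M)$ have the same properties.

Conversely, let $x_1,\dots,x_k$ normally generate $\pi_1(M)$, and let $A$ present the linking form with respect to them. Represent the $x_i$ by a framed link $C=C_1\cup\dots\cup C_k$, with exterior $X$, meridians $m_i$ and longitudes $\ell_i$. We first arrange that surgery on $C$ gives a homology sphere.

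Since the $x_i$ generate $H_1(M)$, the map
$$\Z^k\oplus\Z^k=H_1(\partial X)\to H_1(X),\qquad (u,r)\mapsto\sum r_i\ell_i-\sum u_im_i,$$
is onto. Hence $H^2(X)\cong H_1(X,\partial X)$ embeds in $H_0(\partial X)$, and so $H_1(X)$ is torsion-free. The kernel $\mathcal K$ of the map is therefore a Lagrangian direct summand, that is, $\mathcal K=\mathcal K^\perp$ for the form $u^Tr'-u'^Tr$. Its projection to the second factor is $A\Z^k$. For $r,r'\in S$, put $\phi(r,r')=u^Tr'$, where $(u,r)\in\mathcal K\otimes\Q$. This is the rational linking number of $\sum r_i\ell_i$ with $\sum r_i'C_i$ in $M$, so it reduces modulo $\Z$ to the linking form. Thus $\phi_A-\phi$ is an integral symmetric form on $S$, and it extends to $\Z^k$. Crossing changes between the $C_i$ and changes of framing alter $\phi$ by the restriction of an arbitrary integral symmetric form, and they preserve the homotopy classes of the $C_i$. We may therefore assume that $\phi=\phi_A$. Then $(u,Au)\in\mathcal K^\perp=\mathcal K$ for every $u\in\Z^k$. This shows that the $\ell_i$ generate $H_1(X)$, so the result $Y$ of surgery on $C$ is a homology sphere.

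Both $M$ and $Y$ are Dehn fillings of $X$. The subgroup $R$ of Theorem~\ref{thm:transfer} is normally generated by the $m_i$, and
$$\pi_1(Y)/R\cong\pi_1(M)/\langle\!\langle x_1,\dots,x_k\rangle\!\rangle=1.$$
So $R=\pi_1(Y)$, which is perfect. By Lemma~\ref{lem:replacement} and Theorem~\ref{thm:transfer}, there are a handlebody $H\subset\Int X$ and a replacement $H'$ such that $Y(H')\cong S^3$ and $M(H')\succeq M$. These two manifolds are the fillings of $X(H')$ along the $\ell_i$ and along the $m_i$ respectively. Hence $M(H')$ is integral surgery on a $k$-component link in $S^3$.

Finally, suppose that $H_1(M)$ is torsion-free, and let $x_1,\dots,x_k$ be any normal generators. The kernel of $\Z^k\to H_1(M)$ is a direct summand. If the columns of a matrix $J$ form a basis of it, then $A=JJ^T$ presents the linking form with respect to the $x_i$.
\end{proof}

In particular, if $H_1(M)=\Z^k$ and $\pi_1(M)$ has weight $k$, then some $M'\succeq M$ is zero surgery on a $k$-component link with vanishing linking numbers. For $k=1$, this applies to the manifolds of~\cite{HKMP} mentioned in the introduction.

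\appendix
\section{Proof of Lemma~\ref{lem:tuples}}

We use the stable form of the Forster--Swan theorem~\cite[Theorem~B]{EE}. As $\Lambda$ is noetherian of dimension two, it says the following for the module $\Lambda^m$: if $v_1,\dots,v_N$ generate $\Lambda^m$ and $N>m+2$, then there are $p_i\in\Lambda$ such that the elements $v_i+p_iv_N$ with $i<N$ still generate.

\begin{proof}[Proof of Lemma~\ref{lem:tuples}]
Fix a surjection $f\colon\Lambda^m\to\mathcal H$, and let $h_1,\dots,h_k$ generate $\mathcal H$. Choose lifts $v_1,\dots,v_k\in\Lambda^m$, and let $v_{k+1},\dots,v_N$ generate $\ker f$. Together they generate $\Lambda^m$. Since $k\geq m+2$, we can eliminate $v_N,\dots,v_{k+1}$ one after the other. Each step alters the remaining vectors only by elements of $\ker f$. We obtain lifts of the $h_i$ which define a surjection $v\colon\Lambda^k\to\Lambda^m$. It splits, and its kernel is projective, hence free~\cite{Swan}. After composing with an automorphism of $\Lambda^k$, the map $v$ is therefore the projection onto the first $m$ coordinates. Thus every generating $k$-tuple lies in the orbit of $(f(e_1),\dots,f(e_m),0,\dots,0)$.
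\end{proof}

\end{document}
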